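\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{chunk}[theorem]{}
\numberwithin{equation}{theorem}

\newcommand{\del}{\partial}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\ve}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
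\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\syz}{syz}
\DeclareMathOperator{\curv}{curv}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title[Uniform Exponential Growth]{Uniform Exponential Growth of Syzygies of the Residue Field Via Minimal Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Avramov, the Betti numbers $\beta_n$ of the residue field of a local ring grow exponentially unless the ring is a complete intersection. We show that the rate has a lower bound which does not depend on the ring: there is an absolute constant $c>1$ such that $\beta_{n+1}\geq c\,\beta_n$ for every $n\geq 0$ and every Noetherian local ring that is not a complete intersection. In particular, no residue field has curvature strictly between $1$ and $c$. The proof counts monomials in minimal models. For rings that are not Cohen--Macaulay it also uses a version of Faltings' criterion for complete intersections in which the ambient ring may be singular.
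\end{abstract}

\maketitle

\section*{Introduction}

This paper concerns how fast the minimal free resolution of the residue field of a local ring $(R,\m,k)$ is forced to grow. Over a complete intersection the Betti numbers $\beta_n^R(k)$ grow polynomially \cite{Tate}. Gulliksen \cite{Gu} proved the converse, and Avramov \cite{Av84} proved that over every other ring they grow exponentially. The base of that exponential depends on $R$, and the proof allows it to approach $1$ as the embedding dimension increases.

For some classes of rings there is a base that does not depend on the ring. Over a Golod ring which is not a hypersurface, the Betti numbers of $k$ dominate the Fibonacci numbers. Over a ring of depth zero and Burch index at least $2$, Dao and Eisenbud \cite{DE} find $k$ as a summand of all high syzygies of every non-free module. DeBellevue and Miller \cite{DM} explain these summands using differential graded (dg) resolutions over an ambient regular ring, and they note that $\syz_{10n}^R(k)$ has at least $2^n$ of them \cite[Remark 4.4]{DM}. Thus all such rings have growth rate at least $2^{1/10}$. These arguments find copies of the resolution of $k$ inside itself, which is impossible in general: over an Artinian Gorenstein ring, for example, the syzygies of $k$ are indecomposable. Our main result, proved as Theorem \ref{thm:betti}, is that a uniform rate exists for all rings, and that it holds at every step of the resolution.

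\begin{introthm}\label{intro:betti}
There is an absolute constant $c>1$ such that, for every Noetherian local ring $(R,\m,k)$ which is not a complete intersection,
\[
\beta_{n+1}^R(k)\geq c\,\beta_n^R(k)\qquad\text{for all } n\geq 0 .
\]
One can take $c=1+2^{-73}$.
\end{introthm}

In particular the curvature $\curv_R(k)=\limsup_n\beta_n^R(k)^{1/n}$ never lies in the interval $(1,c)$, and a single ratio of consecutive Betti numbers below $c$ forces $R$ to be a complete intersection. To our knowledge no such gap was known, even for Artinian rings. There has been much recent progress on growth over a fixed ring. Kimura \cite{Ki} bounds the ratios of consecutive Betti numbers of modules of infinite projective dimension from both sides. Lyle \cite{Ly} shows that these Betti numbers are at least a positive multiple of the powers of the curvature, and that the Bass numbers of a non-Gorenstein ring grow exponentially. The constants in those theorems depend on $R$. Our value of $c$ is surely far from optimal; see Remark \ref{rmk:sharp}.

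We deduce Theorem \ref{intro:betti} from a statement about the deviations $\ve_n(R)$, which count the variables in a minimal dg algebra resolution of $\widehat R$ over a regular ring. It is established in Theorem \ref{thm:general}.

\begin{introthm}\label{intro:deviations}
Let $R$ be a Noetherian local ring which is not a complete intersection. There are positive integers $a$ and $d_0<d_1<\cdots$ such that $2^{63}\leq d_0\leq 2^{67}\ve_2(R)$ and, for all $j\geq 0$,
\[
\tfrac43\, d_j\leq d_{j+1}\leq 5a\,d_j
\qquad\text{and}\qquad
\ve_{d_j}(R)\geq a\exp(2^{-57}d_j).
\]
\end{introthm}

The classical proofs of exponential growth, due to F\'elix, Halperin, and Thomas \cite{FHT} in topology and to Avramov in algebra, use only that a certain dg algebra has no homology above some degree $a$. No uniform rate holds in that generality; see Example \ref{ex:dg}. We follow their strategy of showing that many variables in one range of degrees force many more in a later range, but we do so with a threshold that is \emph{linear} in $a$. To reach the threshold, we replace the ambient regular ring by a complete intersection $Q'$, of codimension as large as possible, over which $R=Q'/J$ still has finite projective dimension $a$. The support variety of $R$ over $Q'$ then has the largest possible dimension, namely the number $v$ of generators of $J$. This produces enough variables provided that $a$ is at most a fixed multiple of $v$.

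For Cohen--Macaulay rings one has $a\leq v$. In general there is no bound on $a$ in terms of $v$, since three-generated ideals can have any projective dimension \cite{Br}. We therefore localize and apply the following result, proved as Theorem \ref{thm:criterion}. It is modeled on a criterion of Faltings \cite{Fa}, in which the ambient ring is regular.

\begin{introthm}\label{intro:criterion}
Let $Q$ be a local complete intersection ring, and let $J$ be a proper ideal of positive height generated by $v$ elements. Suppose that $J_\p$ is generated by a regular sequence for every non-maximal prime $\p\supseteq J$. If $\dim Q>3v$, then $J$ is generated by a regular sequence.
\end{introthm}

Section \ref{sec-background} recalls minimal models and support. Section \ref{sec-preliminaries} contains two lemmas on the length of monomials in a minimal model. In Section \ref{sec-full} we use them to prove Theorem \ref{intro:deviations} for dg algebras of full support. We apply this to rings, first to Cohen--Macaulay rings (and, more generally, to quotients of any local ring by a perfect ideal) in Section \ref{sec-cm}, and then to all rings in Section \ref{sec-general}. Section \ref{sec-betti} passes from deviations to Betti numbers. There are no restrictions on the characteristic.

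\section{Background}\label{sec-background}

\begin{chunk}
Local rings are commutative and Noetherian. Dg algebras are non-negatively graded and graded-commutative, and their elements of odd degree square to zero. The degree of $x$ is written $|x|$. For a graded vector space $M$ we write $M(t)=\sum_j\dim_k(M_j)\,t^j$.

Let $X=\bigsqcup_{i\geq1}X_i$ be a graded set with each $X_i$ finite. Then $Q[X]$ denotes the tensor product of the exterior algebra over $Q$ on the variables of odd degree with the polynomial ring on those of even degree. For a cycle $x$ in a dg algebra $A$, we write $A\langle y\mid\del y=x\rangle$ for Tate's extension \cite{Tate}, in which $y$ is an exterior variable if $|x|$ is even and a divided power variable if $|x|$ is odd. It is free over $A$ on the elements $y^{(i)}$, where $i\leq 1$ in the exterior case, and $\del y^{(i)}=xy^{(i-1)}$.
\end{chunk}

\begin{definition}\label{dfn-minimal}
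A \emph{minimal algebra} over a field $k$ is a dg algebra $B=k[X]$ with $\del X\subseteq (X)^2$. Its quotients $k[X_{\geq n}]=B/(X_{<n})$ are again minimal algebras. If $a\geq1$ and $\HH_{>a}(B)=0$, we set
\[
\overline B=B/(B_{>a}+\del B_{a+1}).
\]
This is a finite dimensional dg algebra concentrated in degrees $0,\dots,a$, and $B\to\overline B$ is a quasi-isomorphism.
\end{definition}

\begin{chunk}\label{chu-model}
Let $(Q,\n,k)\to R$ be a surjective local homomorphism with kernel $I$. It has a \emph{minimal model}, that is, a dg algebra resolution $Q[X]\xrightarrow{\simeq}R$ such that $k\otimes_QQ[X]$ is a minimal algebra. The set $\del(X_1)$ minimally generates $I$; see \cite[\S7.2]{Av98}.

For any local ring $R$, take a minimal Cohen presentation $Q\to\widehat R$, so that $Q$ is regular and $I\subseteq\n^2$. The \emph{deviations} of $R$ are $\ve_1(R)=\edim R$ and $\ve_n(R)=\card X_{n-1}$ for $n\geq2$. By \cite[\S7.1 and 7.2.6]{Av98}, the Poincar\'e series of $k$ is
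\begin{equation}\label{eq:product}
P^R_k(t)=\sum_{n\geq0}\beta_n^R(k)\,t^n
=\prod_{n\text{ odd}}(1+t^n)^{\ve_n(R)}\prod_{n\text{ even}}(1-t^n)^{-\ve_n(R)} .
\end{equation}
The ring $R$ is a \emph{complete intersection} if $I$ is generated by a regular sequence, or equivalently if $\ve_3(R)=0$. If $R$ is not a complete intersection then $I$ is not principal, so $\ve_1(R)\geq2$ and $\ve_2(R)\geq 2$.
\end{chunk}

\begin{chunk}\label{chu-localization}
A flat local extension $(R,\m)\to(R',\m R')$ preserves the dimension and the Betti numbers of the residue field, and hence the deviations. There is such an extension with $R'$ complete and with algebraically closed residue field.

If $R$ is a quotient of a regular local ring, then $\ve_n(R_\p)\leq\ve_n(R)$ for every prime $\p$ and every $n$ \cite[\S7.4]{Av98}.
\end{chunk}

\begin{chunk}\label{chu-support}
We recall the complex that computes support varieties; compare \cite{AB,Po}. Let $B=k[X]$ be a minimal algebra. Choose variables $x_1,\dots,x_v\in X_1$, and let $\Lambda\subseteq B$ be the exterior algebra they generate. Let $S=k[\chi_1,\dots,\chi_v]$, with each $\chi_i$ in cohomological degree $2$. For a non-negatively graded dg $\Lambda$-module $M$ which is finite dimensional in each degree, let $M^\vee$ be its graded $k$-dual, and set
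\[
C(M)=S\otimes_kM^\vee,\qquad
\delta(s\otimes\phi)=s\otimes(\phi\circ\del)+\sum_{i=1}^v\chi_is\otimes(\phi\circ x_i).
\]
The functor $C$ is exact, and the filtration by degree in $S$ shows that it preserves quasi-isomorphisms. The complex $C(\Lambda)$ is the Koszul resolution of $k$ over $S$. Filtering $B$ by the degree in the remaining variables gives subquotients which are sums of shifts of $\Lambda$. It follows that the inclusion
\begin{equation}\label{eq:fiber}
\bigl(B/(x_1,\dots,x_v)\bigr)^\vee\hookrightarrow C(B)
\end{equation}
is a quasi-isomorphism.
\end{chunk}

\begin{definition}\label{dfn-full}
A minimal algebra $B=k[X]$ has \emph{full support} if, when $x_1,\dots,x_v$ are all the elements of $X_1$, the $S$-module $\HH(C(B))$ is not torsion.
\end{definition}

It is convenient to name the conclusion of Theorem \ref{intro:deviations}.

\begin{definition}\label{dfn-growth}
A \emph{growth sequence} for non-negative integers $(\ve_n)_{n\geq2}$ is a sequence of integers $d_0<d_1<\cdots$ such that, for some integer $a\geq1$ and all $j\geq0$,
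\[
2^{63}\leq d_0\leq 2^{67}\ve_2,\qquad
\tfrac43\,d_j\leq d_{j+1}\leq 5a\,d_j,\qquad
\ve_{d_j}\geq a\exp(2^{-57}d_j).
\]
Note that it remains a growth sequence when the numbers $\ve_n$ are increased.
\end{definition}

\section{Preliminaries: word length}\label{sec-preliminaries}

In this section we show that a bound on the homology of a minimal algebra bounds the length of the monomials that can carry homology in its quotients. We then give two estimates for counting such monomials. The first lemma is a form of the mapping theorem of F\'elix and Halperin \cite{FH}, and we include a proof that is valid in every characteristic.

\begin{lemma}\label{lem:mapping}
Let $B=k[X]$ be a minimal algebra with $\HH_{>a}(B)=0$, where $a\geq1$, and let $A=k[X_{\geq n}]$. Then every cycle of $A$ that lies in $(X_{\geq n})^{a+1}$ is a boundary in $A$. Consequently, for all $j$,
\[
\dim_k\HH_j(A)\leq\dim_k\bigl(A/(X_{\geq n})^{a+1}\bigr)_j .
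\]
\end{lemma}

\begin{proof}
Say that a minimal algebra $A=k[Y]$ is \emph{short} if there is a quasi-isomorphism of dg algebras $\psi\colon A\to A'$ with $\psi((Y)^{a+1})=0$. In that case every cycle in $(Y)^{a+1}$ is a boundary, so $\HH(A)\to\HH(A/(Y)^{a+1})$ is injective. The map $B\to\overline B$ shows that $B$ is short. It therefore suffices to prove that if $A=k[Y]$ is short and $x\in Y$ has least degree, then $A/(x)$ is short.

The variable $x$ is a cycle. Set $E=A\langle y\mid\del y=x\rangle$ and $\mathfrak a=(Y)E$. Then $\del E\subseteq\mathfrak a$ and $\del\mathfrak a\subseteq\mathfrak a^2$. The map $\psi$ extends to a quasi-isomorphism $E\to A'\langle y\mid\del y=\psi(x)\rangle$ which kills $\mathfrak a^{a+1}$. Since $k[x]\langle y\rangle\simeq k$ and $A$ is semifree over $k[x]$, the surjection $E\to A/(x)$ is a quasi-isomorphism. As $A/(x)$ is a free graded-commutative algebra, this surjection has a dg algebra section $\sigma$ \cite[2.1.9]{Av98}, which is again a quasi-isomorphism.

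We claim that $\sigma(z)\in\mathfrak a$ for every variable $z$ of $A/(x)$. By induction on $|z|$ and minimality, $\del\sigma(z)=\sigma(\del z)$ lies in $\mathfrak a^2$. If the claim fails for $z$, then $\sigma(z)=\gamma y^{(i)}+u$ with $0\neq\gamma\in k$, $i\geq1$, and $u\in\mathfrak a$. Applying $\del$ gives $xy^{(i-1)}\in\mathfrak a^2$, which is false because $E$ is free over $A$ on the $y^{(i)}$. This proves the claim, and so the composite $A/(x)\to E\to A'\langle y\rangle$ shows that $A/(x)$ is short.
\end{proof}

\begin{lemma}\label{lem:count}
Let $V$ be a finite set of variables of positive degree, let $a\geq1$ be an integer, and let $0<t<1$.
\begin{enumerate}
\item With $w=\sum_{x\in V}t^{|x|}$, one has $\bigl(k[V]/(V)^{a+1}\bigr)(t)\leq\bigl(e(1+w/a)\bigr)^a$.
\item If $(V)^{a+1}\subseteq(u_1,\dots,u_q)$, where $u_j\in k[V]_{b_j}$ and $b_j>0$, then
\[
\frac34\sum_{x\in V}\frac{t^{|x|}}{1+t^{|x|}}\leq a\log4+\sum_{j=1}^q\frac{t^{b_j}}{1-t^{b_j}} .
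\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $V$ is nonempty. For $0<s\leq1$ set
\[
E(s)=\prod_{|x|\text{ odd}}(1+st^{|x|})\prod_{|x|\text{ even}}(1-st^{|x|})^{-1}.
\]
This is the sum of $s^{i}t^{j}$ over all monomials of $k[V]$, where $i$ is the length of the monomial and $j$ is its degree. Hence
\begin{equation}\label{eq:short}
\bigl(k[V]/(V)^{a+1}\bigr)(t)\leq s^{-a}E(s).
\end{equation}
For $s<1$ one has $\log E(s)\leq sw/(1-s)$. Taking $s=a/(a+w)$ gives (1).

For (2), if $M$ is a graded quotient of $k[V]$, then $(M/u_jM)(t)\geq(1-t^{b_j})M(t)$. Applying this $q$ times, and then \eqref{eq:short} with $s=1/4$, we get
\[
E(1)\prod_{j=1}^q(1-t^{b_j})\leq\bigl(k[V]/(u_1,\dots,u_q)\bigr)(t)\leq 4^aE(1/4).
\]
Now take logarithms and use the inequality $\log y\geq1-1/y$. It shows that each $x\in V$, of either parity, contributes at least $\frac34t^{|x|}/(1+t^{|x|})$ to $\log E(1)-\log E(1/4)$. It also shows that $-\log(1-t^{b_j})\leq t^{b_j}/(1-t^{b_j})$.
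\end{proof}

\section{Full support case}\label{sec-full}

In this section $B=k[X]$ is a minimal algebra of full support, $v=\card X_1$, and $a$ is an integer such that
\[
\HH_{>a}(B)=0\qquad\text{and}\qquad 1\leq a\leq3v .
\]
We first find one range of degrees that contains many variables, and then show that every such range is followed by another. We begin by making ``many'' precise.

\begin{chunk}\label{chu-window}
Set $\tau=\exp(-2^{-56})$. For an integer $n\geq2$, let
\[
W(n)=\{x\in X\mid n\leq|x|<3n/2\}.
\]
Call $n$ \emph{heavy} if $\sum_{x\in W(n)}\tau^{|x|}\geq256a$.

Given $m_0\geq2$, define $m_{l+1}=\lceil3m_l/2\rceil$. Then $m_l\geq(3/2)^lm_0$, and the sets $W(m_l)$ partition $X_{\geq m_0}$.
\end{chunk}

Full support enters only through the next lemma.

\begin{lemma}\label{lem:homology}
For every integer $N\geq1$ one has
\[
\sum_{j\leq a+2Nv}\dim_k\HH_j(k[X_{\geq2}])\geq(N/2)^v .
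\]
\end{lemma}

\begin{proof}
Let $C=C(\overline B)$, formed using all of $X_1$. For a cochain complex $C'$, write $h(C')=\sum_{j\leq a+2Nv}\dim_k\HH^j(C')$. By \eqref{eq:fiber}, the sum in the statement is $h(C)$.

The $S$-module $C$ is finite free, with basis in degrees $0,\dots,a$, and $\HH(C)$ has positive rank. Since $S$ is free of rank $N^v$ over $S'=k[\chi_1^N,\dots,\chi_v^N]$, we get
\[
\rank_{S'}C-2\rank_{S'}\delta=\rank_{S'}\HH(C)\geq N^v .
\]
The rank of a matrix cannot increase under specialization, so the total homology of $C/(\chi_1^N,\dots,\chi_v^N)C$ has dimension at least $N^v$. This complex vanishes in degrees above $a+2Nv$, and hence $h\bigl(C/(\chi_1^N,\dots,\chi_v^N)C\bigr)\geq N^v$.

On $C'=C/(\chi_1^N,\dots,\chi_{i-1}^N)C$ the element $\chi_i^N$ is regular, so there are exact sequences
\[
\HH^j(C')\to\HH^j(C'/\chi_i^NC')\to\HH^{j+1-2N}(C').
\]
Thus $h(C'/\chi_i^NC')\leq2h(C')$. Using this for $i=1,\dots,v$ gives $N^v\leq2^vh(C)$.
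\end{proof}

\begin{lemma}\label{lem:seed}
Some integer $n$ with $2\leq n\leq2^{56}v$ is heavy.
\end{lemma}

\begin{proof}
Set $N=2^{54}$, $L=a+2Nv\leq2^{56}v$, and $t=\tau^2=\exp(-1/2N)$. Let $V$ be the set of variables with degrees in $[2,L]$, and let $w=\sum_{x\in V}t^{|x|}$. Lemmas \ref{lem:homology}, \ref{lem:mapping}, and \ref{lem:count}(1) give, in turn,
\[
t^L(N/2)^v\leq\sum_{j\leq L}\dim_k\HH_j(k[X_{\geq2}])\,t^j
\leq\bigl(k[V]/(V)^{a+1}\bigr)(t)\leq\bigl(e(1+w/a)\bigr)^a .
\]
The left side equals $t^a(N/2e)^v$. This exceeds $(2^{17}t)^a$, because $N/2e>2^{51}$ and $v\geq a/3$. As $e/t<4$, we conclude that $1+w/a>2^{15}$.

Suppose that no integer in $[2,L]$ is heavy. Use the partition in \ref{chu-window} with $m_0=2$, for which $m_l\geq2^{1+\lfloor l/2\rfloor}$. For $x\in W(m_l)$ we have $t^{|x|}\leq\tau^{m_l}\tau^{|x|}$, and so
\[
\frac wa\leq256\sum_{l\geq0}\tau^{m_l}\leq512\sum_{j\geq1}\exp(-2^{j-56})\leq512\cdot56 .
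\]
In the last step, the terms with $j\leq55$ are each at most $1$, and the others have sum less than $1$. Since $1+512\cdot56<2^{15}$, this is a contradiction.
\end{proof}

\begin{lemma}\label{lem:propagate}
If $n$ is heavy, then some integer $n'$ with $2n<n'\leq3an$ is heavy.
\end{lemma}

\begin{proof}
Set $V=W(n)$ and $A=k[X_{\geq n}]$, and let $p\colon A\to k[V]$ be the map of graded algebras which fixes $V$ and kills the other variables. By minimality, the variables of degree at most $2n$ are cycles in $A$. So, by Lemma \ref{lem:mapping}, every monomial of length $a+1$ in $V$ is a boundary in $A$. Applying $p$ and the Leibniz rule, we see that it lies in the ideal of $k[V]$ generated by the elements $p(\del x)$ with $|x|>2n$. Its degree is less than $3n(a+1)/2\leq3an$. Therefore
\[
(V)^{a+1}\subseteq\bigl(\,p(\del x)\bigm|x\in X,\ 2n<|x|\leq3an\,\bigr).
\]

We apply Lemma \ref{lem:count}(2) to this inclusion with $t=\tau\cdot16^{-1/n}$. For $x\in V$ we have $\tau^{|x|}/64\leq t^{|x|}\leq1/16$. Since $n$ is heavy, the left side of the inequality in that lemma is at least
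\[
\frac34\cdot\frac{16}{17}\cdot\frac{256a}{64}>2.8\,a .
\]

For the right side, use the partition in \ref{chu-window} with $m_0=2n+1$. If $x\in W(m_l)$, then $|\del x|=|x|-1\geq2n(3/2)^l\geq(2+l)n$, and hence
\[
t^{|x|-1}\leq\tau^{|x|-1}16^{-2-l}\leq1/256 .
\]
If none of the integers $m_l\leq3an$ were heavy, the right side would be at most
\[
a\log4+\frac{256}{255}\cdot\frac{256a}{\tau}\sum_{l\geq0}16^{-2-l}
=a\Bigl(\log4+\frac{256}{255}\cdot\frac{256}{240\,\tau}\Bigr)<2.5\,a,
\]
which is a contradiction.
\end{proof}

Combining the last two lemmas gives the main result of this section.

\begin{theorem}\label{thm:full}
Let $B=k[X]$ be a minimal algebra of full support, and set $v=\card X_1$. Suppose that $\HH_{>a}(B)=0$ for an integer $a$ with $1\leq a\leq3v$. Then $(\card X_{n-1})_{n\geq2}$ has a growth sequence.
\end{theorem}

\begin{proof}
By Lemmas \ref{lem:seed} and \ref{lem:propagate} there are heavy integers $n_j$ with $n_0\leq2^{56}v$ and $2n_j<n_{j+1}\leq3an_j$. The elements of $W(n_j)$ have at most $n_j$ different degrees. So there is an integer $d_j$ with
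\[
n_j+1\leq d_j<\tfrac32n_j+1
\qquad\text{and}\qquad
\card X_{d_j-1}\geq\frac{256a}{n_j}\,\tau^{1-d_j}\geq\frac a{d_j}\exp(2^{-56}d_j).
\]
Then $d_0\leq2^{57}v$, and
\[
\tfrac43\,d_j\leq2n_j+2\leq d_{j+1}\leq\tfrac92an_j+1\leq5a\,d_j .
\]
Discard the terms $d_j<2^{63}$ and renumber. The new first term is at most the larger of $2^{57}v$ and $5a\cdot2^{63}$, so it is at most $2^{67}v$. Finally, $d\leq\exp(2^{-57}d)$ for all $d\geq2^{63}$, so $\card X_{d_j-1}\geq a\exp(2^{-57}d_j)$.
\end{proof}

The next example shows that bounded homology alone is not enough.

\begin{example}\label{ex:dg}
For $n\geq2$, consider the dg algebra with basis $1,u,u'$, where $|u|=|u'|=n$, with zero differential and with $(u,u')^2=0$. Its bar construction has zero differential, so the Poincar\'e series of $k$ is $1/(1-2t^{n+1})$. The growth rate $2^{1/(n+1)}$ tends to $1$ with $n$. Here the top homology is in degree $a=n$, while $v=0$. Thus Theorem \ref{intro:betti} has no analogue for dg algebras with finite dimensional homology.
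\end{example}

\section{Cohen--Macaulay case}\label{sec-cm}

The minimal algebra of a ring need not have full support; for instance, support is never full for a quotient by a regular element in the square of the maximal ideal. In this section we arrange full support by changing the ambient ring. Factoring out equations that lie outside the support variety is a technique of Avramov \cite{Av89}.

\begin{lemma}\label{lem:strip}
Let $(Q,\n,k)$ be a local ring with $k$ infinite, and let $Q[X]$ be a minimal model of $R=Q/I$. Suppose that $\pd_QR<\infty$ and that $I$ is not generated by a regular sequence. After a $Q$-linear change of the variables $X_1=\{x_1,\dots,x_g\}$, there is an integer $0\leq r<g$ with the following properties.
\begin{enumerate}
\item The sequence $\del x_1,\dots,\del x_r$ is regular, and $R$ has finite projective dimension over $Q'=Q/(\del x_1,\dots,\del x_r)$.
\item The minimal algebra $B=k[X]/(x_1,\dots,x_r)$ has $\HH(B)\cong\Tor^{Q'}(k,R)$.
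\item The algebra $B$ has full support.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition (1) holds for $r=0$. Choose the variables and $r$ so that (1) holds with $r$ as large as possible. The hypothesis on $I$ gives $r<g$.

The Koszul complex $Q[x_1,\dots,x_r]$ resolves $Q'$, and $Q[X]$ is semifree over it. So $Q'\otimes_{Q[x_1,\dots,x_r]}Q[X]$ is a $Q'$-free resolution of $R$, which proves (2). This argument uses only that $\del x_1,\dots,\del x_r$ is regular.

Suppose that (3) fails. By (1) and (2) we may form $\overline B$. The finite free $S$-module $C(\overline B)$ has torsion homology, so the rank of $\delta$ is half that of $C(\overline B)$. Since $k$ is infinite, $\delta$ keeps this rank at some nonzero point $(\gamma_{r+1},\dots,\gamma_g)\in k^{g-r}$, and the specialization of $C(\overline B)$ at that point is exact.

The ideal $J=IQ'$ is nonzero and has finite projective dimension, so it contains a regular element, and then so does $\n J$. By prime avoidance for cosets \cite[Theorem 124]{Ka}, every coset of $\n J$ in $J$ contains a regular element. Hence there are lifts $\tilde\gamma_i\in Q$ of the $\gamma_i$ such that, for $x=\sum_{i>r}\tilde\gamma_ix_i$, the element $\del x$ is regular on $Q'$. After a change of the variables $x_{r+1},\dots,x_g$, we may assume that $x=x_{r+1}$.

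Now apply \ref{chu-support} with the single variable $x$. The complex associated to $\overline B$ is finite free over $k[\chi]$, and its specialization at $\chi=1$ is the exact complex found above. Its homology is therefore torsion, and so finite dimensional. By \eqref{eq:fiber} and the proof of (2), the space
\[
\HH(B/(x))\cong\Tor^{Q'/(\del x)}(k,R)
\]
is finite dimensional. Thus (1) holds for $r+1$, contrary to the choice of $r$.
\end{proof}

\begin{chunk}\label{chu-reduction}
In the situation of Lemma \ref{lem:strip}, set $a=\pd_{Q'}R$ and $v=g-r$. Then $v$ is the minimal number of generators of $J=IQ'$, and $a\geq1$ because $J\neq0$. The algebra $B$ has $v$ variables of degree $1$, and it has the same variables as $Q[X]$ in higher degrees. By Theorem \ref{thm:full}, \emph{if $a\leq3v$, then $(\card X_{n-1})_{n\geq2}$ has a growth sequence}.
\end{chunk}

Applied to a minimal Cohen presentation, the following establishes Theorem \ref{intro:deviations} for Cohen--Macaulay rings.

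\begin{theorem}\label{thm:cm}
Let $(Q,\n,k)$ be any local ring, and let $I$ be a perfect ideal which is not generated by a regular sequence. If $Q[X]$ is a minimal model of $R=Q/I$, then $(\card X_{n-1})_{n\geq2}$ has a growth sequence.
\end{theorem}

\begin{proof}
After the flat base change $Q\to Q[z]_{\n Q[z]}$ we may assume that $k$ is infinite. In the notation of \ref{chu-reduction}, the Auslander--Buchsbaum formula gives
\[
a=\depth Q'-\depth R=\pd_QR-r=\grade I-r\leq g-r=v .\qedhere
\]
\end{proof}

\section{General case}\label{sec-general}

In this section we prove Theorem \ref{intro:criterion} and use it to remove the Cohen--Macaulay hypothesis. The idea is that a punctured spectrum defined by few equations has no cohomology in low positive degrees. The Chern classes of its conormal bundle then vanish, and this limits the analytic spread of the defining ideal.

\begin{chunk}\label{chu-perverse}
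We use $\ell$-adic cohomology on schemes of finite type over an algebraically closed field $k$, where $\ell$ is a prime invertible in $k$. We need three facts about the middle perversity, all from \cite{BBD}.
\begin{enumerate}
\item If $Z$ is defined by $g$ equations in a smooth variety $W$, then $\Ql[\dim W-g]$ lies in ${}^pD^{\geq0}(Z)$. Indeed, restriction to the zero locus of one function has perverse amplitude $[-1,0]$ \cite[4.1.10]{BBD}.
\item If $\mathcal K\in{}^pD^{\geq0}(Z)$ and $\iota\colon T\to Z$ is a closed immersion, then $\iota^!\mathcal K$ lies in ${}^pD^{\geq0}(T)$. In particular, its cohomology sheaves vanish in degrees below $-\dim T$.
\item If $\pi\colon Y'\to Y$ is projective and $Y'$ is smooth of dimension $d$, then $R\pi_*\Ql[d]\cong\bigoplus_i\cP_i[-i]$ with each $\cP_i$ perverse. This is part of the decomposition theorem \cite[\S\S5.4, 6.1, 6.2]{BBD}. Over an open set where $\pi$ is finite, $\cP_i=0$ for $i\neq0$.
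\end{enumerate}
For a locally free quotient $\cE$ of $\mathcal O_U^{\,v}$, we write $\PP(\cE)\subseteq U\times\PP^{v-1}$ for $\Proj$ of its symmetric algebra.
\end{chunk}

The use of a perverse sheaf in the next proof is related to the lifting of algebraic cycles to intersection homology in \cite{BBFGK}.

\begin{lemma}\label{lem:geometry}
Let $W$ be a smooth irreducible affine variety over an algebraically closed field, and let $Z\subseteq W$ be a closed subscheme defined by $g$ equations. Let $1\leq h<v$, and let $T\subseteq Z$ be closed with
\[
\dim T\leq\dim W-g-2v .
\]
Let $\cE$ be a locally free quotient of $\mathcal O_U^{\,v}$ of rank $h$ on $U=Z\setminus T$. Then the closure of $\PP(\cE)$ in $Z\times\PP^{v-1}$ has fiber of dimension at most $h-1$ over every closed point $z\in Z$.
\end{lemma}

\begin{proof}
A tilde will denote base change to the henselization of $Z$ at $z$. Cohomology after this base change is the stalk at $z$ of the corresponding higher direct image on $Z$. Let $\xi$ be the hyperplane class of $\PP^{v-1}$.

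By \ref{chu-perverse}(1) and (2), $\HH^i_{\tilde T}(\tilde Z,\Ql)=0$ for $i<2v$. Hence $\HH^i(\tilde U,\Ql)=0$ for $0<i\leq2v-2$. As $2h\leq2v-2$, the Chern classes $c_1(\cE),\dots,c_h(\cE)$ vanish on $\tilde U$. The projective bundle relation then shows that $\xi^h=0$ on $\PP(\cE)\times_U\tilde U$.

Let $Y$ be an irreducible component of the closure of $\PP(\cE)$, with its reduced structure. Set $d=\dim Y$ and $\Gamma=Y\times_ZT$. Every component of $U$ has dimension at least $\dim W-g$, so $d\geq\dim W-g+h-1$. Also $\dim\Gamma\leq\dim T+v-1$. Therefore
\begin{equation}\label{eq:codim}
d-\dim\Gamma\geq v+h>2h .
\end{equation}
Since $Y\setminus\Gamma\subseteq\PP(\cE)$, the class $\xi^h\in\HH^{2h}(\tilde Y,\Ql)$ comes from $\HH^{2h}_{\tilde\Gamma}(\tilde Y,\Ql)$.

By \cite{dJ}, there is a projective, surjective, generically finite map $\pi\colon Y'\to Y$ with $Y'$ smooth and connected. Decompose $R\pi_*\Ql$ as in \ref{chu-perverse}(3). The unit map $\Ql\to R\pi_*\Ql$ spans the one dimensional space
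\[
\HH^0(Y',\Ql)=\bigoplus_i\Hom(\Ql,\cP_i[-d-i]).
\]
Its component for $i=0$ is nonzero, as one sees over a dense open set where $\pi$ is finite. So the other summands vanish, and the unit factors through $\cP_0[-d]$. By \ref{chu-perverse}(2) and \eqref{eq:codim}, we have $\HH^{2h}_{\tilde\Gamma}(\tilde Y,\cP_0[-d])=0$. It follows that $\xi^h$ maps to zero in $\HH^{2h}(\tilde Y,\cP_0[-d])$, and hence in
\[
\HH^{2h}(\tilde Y,R\pi_*\Ql)=\HH^{2h}(Y'_z,\Ql),
\]
where the equality is proper base change.

The projective scheme $Y'_z$ maps onto $Y_z\subseteq\PP^{v-1}$. If $\dim Y_z\geq h$, then some $h$-dimensional subvariety of $Y'_z$ is generically finite over its image, and $\xi^h$ has positive degree on it. This contradicts the vanishing just proved.
\end{proof}

\begin{theorem}\label{thm:criterion}
Let $(Q,\n,k)$ be a local complete intersection ring, and let $J$ be a proper ideal of positive height generated by $v$ elements. Suppose that $J_\p$ is generated by a regular sequence for every prime $\p\supseteq J$ other than $\n$. If $\dim Q>3v$, then $J$ is generated by a regular sequence.
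\end{theorem}

\begin{proof}
The hypotheses ascend, and the conclusion descends, along an extension as in \ref{chu-localization}. So we may assume that $Q$ is complete and $k$ is algebraically closed. Set $n=\dim Q$, and let $h$ be the height of $J$. Since $Q$ is Cohen--Macaulay, we may assume that $h<v$. As $n-v\geq2$, the punctured spectrum of $Q/J$ is connected by Grothendieck's connectedness theorem \cite[XIII, 2.1]{SGA2}. Hence $J/J^2$ is locally free of constant rank $h$ on it.

We first pass to a variety over $k$. By Cohen's theorem, $Q$ is the quotient of $O[[y_1,\dots,y_m]]$ by a regular sequence, where $O$ is either $k$ or a complete discrete valuation ring. Let $\varpi$ generate the maximal ideal of $O$, so $\varpi=0$ if $O=k$. Then
\[
R_0:=Q/(J,\varpi)=k[[y]]/(u_1,\dots,u_g),\qquad m-g=n-v-\dim O\geq2v .
\]
Let $\Phi$ be a matrix over $k[[y]]$ with $v$ rows whose image over $R_0$ presents $E=J\otimes_QR_0$ on the given generators of $J$. The module $E$ is locally free of rank $h$ on the punctured spectrum $U_0$ of $R_0$. In terms of ideals of minors, this means that for some $s$,
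\begin{equation}\label{eq:minors}
(y)^sI_{v-h+1}(\Phi)\subseteq(u)\qquad\text{and}\qquad(y)^s\subseteq I_{v-h}(\Phi)+(u).
\end{equation}
By Popescu's theorem \cite{Pop}, $k[[y]]$ is a filtered colimit of smooth $k[y]$-algebras. So the $u_i$ and $\Phi$ lift to one of these algebras in such a way that \eqref{eq:minors} still holds. Let $W$ be the connected component of its spectrum to which $\Spec k[[y]]$ maps. Let $Z\subseteq W$ be defined by $u_1,\dots,u_g$, and let $T=Z\cap V(y)$. By flatness,
\[
\dim T\leq\dim W-m\leq\dim W-g-2v .
\]
By \eqref{eq:minors}, the cokernel $\cE$ of $\Phi$ is locally free of rank $h$ on $Z\setminus T$, so Lemma \ref{lem:geometry} applies. Let $Y_0$ be the closure of $\PP(E|_{U_0})$ in $\PP^{v-1}_{R_0}$. It maps into the closure of $\PP(\cE)$, and the closed point of $\Spec R_0$ maps to a $k$-point of $Z$. Thus the closed fiber of $Y_0$ has dimension at most $h-1$.

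Next we bound the analytic spread of $J$. Set $G=\operatorname{gr}_J(Q)\otimes_QR_0$. Over $U_0$, the scheme $\Proj G\subseteq\PP^{v-1}_{R_0}$ agrees with $\PP(E|_{U_0})$, because $J$ is locally generated by a regular sequence there. The ring $G$ is the quotient of $Q[Jt,t^{-1}]$ by $t^{-1}$ and $\varpi$. At its homogeneous maximal ideal, $Q[Jt,t^{-1}]$ is catenary and equidimensional of dimension $n+1$. So every irreducible component of $\Spec G$ has dimension at least $n-1$. On the other hand, $\dim G/\n G\leq v<n-1$. Hence no minimal prime of $G$ contains $\n G$, and $\Proj G=Y_0$ as sets. It follows that the analytic spread $\dim G/\n G$ of $J$ is at most $h$.

We finish with the argument of Cowsik and Nori \cite{CN}. As $k$ is infinite, $J$ has a reduction $J'$ generated by $h$ elements. It has height $h$, so it is generated by a regular sequence and is unmixed. Each associated prime $\p$ of $J'$ is a minimal prime of $J$, and $\p\neq\n$. So $J_\p$ is generated by a regular sequence and has no proper reduction \cite{NR}, which gives $J'_\p=J_\p$. Therefore $J=J'$.
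\end{proof}

We can now establish Theorem \ref{intro:deviations}.

\begin{theorem}\label{thm:general}
If a local ring $R$ is not a complete intersection, then $(\ve_n(R))_{n\geq2}$ has a growth sequence.
\end{theorem}

\begin{proof}
We use induction on $\dim R$. By \ref{chu-localization} we may assume that $R$ is complete with algebraically closed residue field. Suppose that $R_\p$ is not a complete intersection for some non-maximal prime $\p$. By induction the deviations of $R_\p$ have a growth sequence, and by \ref{chu-localization} it is one for $R$ as well. So we may assume that $R_\p$ is a complete intersection for every non-maximal $\p$.

Let $R=Q/I$ be a minimal Cohen presentation, and take $Q'$, $J$, $a$, and $v$ as in Lemma \ref{lem:strip} and \ref{chu-reduction}. Write $Q'=Q/(f_1,\dots,f_r)$ with $f_i=\del x_i$. Let $\p\supseteq I$ be a non-maximal prime of $Q$, with residue field $\kappa$. Then $I_\p$ is generated by a regular sequence. By \cite[Theorem 4]{Tate}, $\Tor^{Q'_\p}(\kappa,R_\p)$ is the homology of the exterior algebra on $I_\p/\p I_\p$ with $r$ divided power variables adjoined to kill the classes of $f_1,\dots,f_r$. A linear relation among these classes would give a cycle of degree $2$ none of whose divided powers is a boundary. Since $\pd_{Q'}R$ is finite, there is no such relation. So $f_1,\dots,f_r$ is part of a minimal generating set of $I_\p$, and $J_\p$ is generated by a regular sequence.

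The ideal $J$ has positive height, as it is nonzero of finite projective dimension. It is not generated by a regular sequence, as $R$ is not a complete intersection. Theorem \ref{thm:criterion} now gives $a\leq\dim Q'\leq3v$, and \ref{chu-reduction} completes the proof.
\end{proof}

\section{Betti numbers}\label{sec-betti}

By \eqref{eq:product} we have $\beta_n^R(k)\geq\ve_n(R)$, so Theorem \ref{thm:general} already shows that $\curv_R(k)\geq\exp(2^{-57})$ unless $R$ is a complete intersection. In this section we obtain growth at every step. We show that growth over steps of length $d_{j+1}$ implies growth over steps of length $d_j$ at almost the same rate, and then descend to steps of length one.

\begin{chunk}\label{chu-expanding}
Fix an integer $L$. Let $b(t)=\sum b_mt^m$ be a power series with $0\leq b_0\leq b_1\leq\cdots$, and set $b_m=0$ for $m<0$. Say that $b(t)$ is \emph{$(d,K)$-expanding} if
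\[
b_m\geq Kb_{m-d}\qquad\text{for all } m\leq L .
\]
This property, including the monotonicity of the coefficients, is preserved under multiplication by any series with non-negative coefficients.
\end{chunk}

\begin{lemma}\label{lem:expand}
Let $d,d',r,N$ be positive integers and let $K,K'\geq1$ be real numbers, with
\[
N\geq6Kr\qquad\text{and}\qquad\lfloor rd/d'\rfloor\log K'\geq r\log(16K).
\]
If $b(t)$ is $(d',K')$-expanding, then $(1+t^d)^Nb(t)$ is $(d,K)$-expanding.
\end{lemma}

\begin{proof}
We may assume that $N=\lceil6Kr\rceil\leq8Kr$. The binomial coefficients $s_i=\binom Ni$ then satisfy
\[
s_i\geq2Ks_{i-1}\quad\text{for }1\leq i\leq2r,
\qquad
s_i\leq8Ks_{i-1}\quad\text{for } i>r .
\]
Write $(1+t^d)^Nb(t)=\sum b'_mt^m$. Fix $m\leq L$ and set $w_i=s_ib_{m-d-id}$, so that $b'_{m-d}=\sum_iw_i$. The hypotheses give $b_{q}\geq(16K)^rb_{q-rd}$ for all $q\leq L$. Hence for $i\geq2r$,
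\[
w_i\leq(8K)^r(16K)^{-r}w_{i-r}\leq\tfrac12w_{i-r}.
\]
So the terms with $i\geq2r$ make up at most half of $\sum_iw_i$, and
\[
b'_m\geq\sum_{i=0}^{2r-1}s_{i+1}b_{m-d-id}\geq2K\sum_{i=0}^{2r-1}w_i\geq Kb'_{m-d}.\qedhere
\]
\end{proof}

The following is Theorem \ref{intro:betti}.

\begin{theorem}\label{thm:betti}
Let $(R,\m,k)$ be a local ring which is not a complete intersection, and set $c=1+2^{-73}$. Then $\beta_{n+1}^R(k)\geq c\,\beta_n^R(k)$ for all $n\geq0$.
\end{theorem}

\begin{proof}
Write $\ve_n=\ve_n(R)$. By Theorem \ref{thm:general} there is a growth sequence $(d_j)$; let $a$ be as in Definition \ref{dfn-growth}. Set $\lambda=2^{-58}$, so that $\lambda d_j\geq32$ and $\ve_{d_j}\geq a\exp(2\lambda d_j)$. Define
\[
K_j=\exp(\lambda d_j-16),\qquad G_j(t)=\frac1{1-t}\prod_{i\geq j}(1+t^{d_i})^{\ve_{d_i}} .
\]

Fix $L$. We show by descending induction that $G_j$ is $(d_j,K_j)$-expanding. This is trivial when $d_j>L$. For the step from $j+1$ to $j$, we apply Lemma \ref{lem:expand} with $N=\ve_{d_j}$ and $r=\lceil\lambda d_{j+1}\rceil\leq6a\lambda d_j$. Its first hypothesis holds because
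\[
6K_jr\leq36e^{-16}a\lambda d_j\exp(\lambda d_j)\leq a\exp(2\lambda d_j).
\]
Its second hypothesis holds because $d_j/d_{j+1}\leq3/4$ and $\lambda d_{j+1}\leq r$, whence
\[
\Bigl\lfloor\frac{rd_j}{d_{j+1}}\Bigr\rfloor\log K_{j+1}
\geq\Bigl(\frac{rd_j}{d_{j+1}}-1\Bigr)(\lambda d_{j+1}-16)
\geq r(\lambda d_j-13)\geq r\log(16K_j).
\]
Thus $G_0$ is $(d_0,K_0)$-expanding, and $\log K_0\geq\lambda d_0/2\geq16$.

Next we reach a step length that does not depend on $R$. Set
\[
D=2^{72},\qquad G(t)=(1+t^D)^{\ve_2-2}G_0(t).
\]
We claim that $G$ is $(D,2)$-expanding. If $\ve_2\leq13$, this is clear, since $d_0\leq2^{67}\ve_2\leq D$. Otherwise set $r=\lfloor(\ve_2-2)/12\rfloor\geq1$. Then $\ve_2\leq25r$, so $d_0\leq rD$, and
\[
\Bigl\lfloor\frac{rD}{d_0}\Bigr\rfloor\log K_0\geq\frac{rD}{2d_0}\cdot\frac{\lambda d_0}2=2^{12}r\geq r\log32 .
\]
Lemma \ref{lem:expand} with $K=2$ and $N=\ve_2-2$ proves the claim.

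As $L$ was arbitrary, the coefficients $b_m$ of $G$ are non-decreasing and satisfy $b_m\geq2b_{m-D}$ for all $m$. Their partial sums $\sigma_m=b_0+\dots+b_m$ therefore satisfy $\sigma_m\leq2Db_m$, and so
\[
\sigma_{m+1}\geq\sigma_m+b_m\geq c\,\sigma_m .
\]
In other words, $(1-ct)\sigma(t)$ has non-negative coefficients, where
\[
\sigma(t)=\sum_m\sigma_mt^m=\frac{(1+t^D)^{\ve_2-2}}{(1-t)^2}\prod_{j\geq0}(1+t^{d_j})^{\ve_{d_j}} .
\]

Finally, $P^R_k(t)/\sigma(t)$ has non-negative coefficients. This follows from \eqref{eq:product}, from $\ve_1,\ve_2\geq2$, and from the identities
\[
\frac{(1+t)^2}{(1-t^2)^2}=\frac1{(1-t)^2},\qquad
\frac1{1-t^2}=\prod_{i\geq1}(1+t^{2^i}),\qquad
\frac1{1-t^d}=\frac{1+t^d}{1-t^{2d}} .
\]
Hence $(1-ct)P^R_k(t)$ has non-negative coefficients, which is the assertion.
\end{proof}

\begin{corollary}\label{cor:criterion}
Let $(R,\m,k)$ be a local ring and $c=1+2^{-73}$. Let $M$ be a nonzero finitely generated $R$-module. Suppose that some syzygy of $M$ has a $k$ summand, or that $M$ is a homomorphic image of a finite direct sum of syzygies of $k$. The following are equivalent.
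\begin{enumerate}
\item $R$ is a complete intersection.
\item $\beta_{n+1}^R(k)<c\,\beta_n^R(k)$ for some $n\geq0$.
\item $\curv_R(M)<c$.
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite{Av96}, no finitely generated module has larger curvature than $k$, and nonzero homomorphic images of finite direct sums of syzygies of $k$ have the same curvature as $k$. So $\curv_R(M)=\curv_R(k)$ in both cases. Over a complete intersection the Betti numbers of $k$ are bounded by a polynomial, which gives (2) and (3). Over any other ring, both fail by Theorem \ref{thm:betti}.
\end{proof}

\begin{remark}\label{rmk:sharp}
We have not determined the best constant. For $R=k[[x,y]]/(x^2,xy)$ one has
\[
P^R_k(t)=\frac{(1+t)^2}{1-2t^2-t^3}=1+2t+3t^2+5t^3+8t^4+\cdots .
\]
So the constant in Theorem \ref{intro:betti} cannot exceed $3/2$, and a uniform lower bound for the curvature cannot exceed $(1+\sqrt5)/2$. Golod's formula shows that this series is the coefficientwise minimum among Golod rings that are not hypersurfaces. We do not know whether it is the minimum among all rings that are not complete intersections. Nor do we know whether there is a gap above $1$ for the curvatures of arbitrary modules.
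\end{remark}

\end{document}
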